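\documentclass[10pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\K}{{\mathbb{K}}}
\newcommand{\F}{{\mathbb{F}}}

\title{Stably split Stein manifolds need not be split}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

We construct exotic Stein structures on Euclidean space whose products
are all standard.

\begin{thm}\label{thm:main}
For every $n\geq 3$ there is a Stein manifold $W$ of finite type,
diffeomorphic to $\R^{2n}$, with the following properties.
\begin{itemize}
\item[(a)] $W\times V$ is deformation equivalent to $\C^n\times V$ for
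every Stein manifold $V$ of finite type and positive dimension.
\item[(b)] The contactization of $W$ is contactomorphic to the standard
$\R^{2n+1}$.
\item[(c)] $W$ has no symplectic embedding into $\C^n$, or into any
other subcritical Stein manifold of complex dimension $n$.
\end{itemize}
For $n\geq 8$ there are infinitely many such manifolds, none of which
embeds symplectically into another.
\end{thm}

Our terminology is that of~\cite{CE}.

{\em Finite type. }On a Stein manifold $(W,J)$ we choose an exhausting
strictly plurisubharmonic Morse function $\phi$ with complete gradient
field. It defines the Liouville form $\theta=-d\phi\circ J$ and the
symplectic form $d\theta$. The manifold has finite type if $\phi$ can be
chosen with finitely many critical points.

{\em Deformation equivalence. }This is the relation generated by
biholomorphisms and Stein homotopies. Equivalent manifolds are exact
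symplectomorphic.

{\em Contactization. }This is $W\times\R$ with the contact structure
$\ker(dz+\theta)$.

{\em Subcritical. }This means that $\phi$ can be chosen with all indices
smaller than the complex dimension. Cieliebak~\cite{Ci1} proved that a
subcritical Stein manifold or domain is deformation equivalent to a
{\em split} one, that is, to a product with $\C$.
\medskip

So every product $W\times V$ splits after a deformation, although $W$
does not even embed into a split manifold of its own dimension. For
$V=\C$ property (a) is no surprise, since subcritical structures obey an
h-principle. A factor such as $\C^*$ is a different matter. By the
K\"unneth formula~\cite{Oa}, it has no effect on whether symplectic
cohomology vanishes. The exotic structures on $\R^{2n}$ of
Seidel--Smith~\cite{SS}, McLean~\cite{Mc} and Abouzaid--Seidel~\cite{AS}
have nonzero symplectic cohomology over some field, so they stay exotic
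after multiplication by $\C^*$. Stabilization of this kind is built into
the approach of Lazarev, Sylvan and Tanaka~\cite{LST} to Weinstein
manifolds and their wrapped Fukaya categories. Theorem~\ref{thm:main}
shows that it loses information already on $\R^{2n}$. An obstruction to
splitting which survives multiplication by even one $V$ must vanish on
$W$. Hence no such obstruction, with any coefficients, can characterize
$\C^n$ or the split manifolds.

\begin{example}
Taking $V=\C^*$ and $V=W$ in (a) gives symplectomorphisms
$$W\times T^*S^1\cong\C^n\times T^*S^1,\qquad W\times W\cong\C^{2n}.$$
Thus the factor $T^*S^1$ cannot be cancelled, and the standard $\C^{2n}$
has an exotic square root. By (b), the standard contact structure on
$\R^{2n+1}$ has a contact form whose Reeb flow is free and proper, with
an exotic symplectic $\R^{2n}$ as its orbit space. This is a counterpart
to Courte's distinct contact manifolds with the same
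symplectization~\cite{Co}.
\end{example}

What distinguishes $W$ from $\C^n$ is that its contact boundary has
another filling. We will deduce Theorem~\ref{thm:main} from the
following result, by which this filling can contain any Stein ball we
like.

\begin{thm}\label{thm:hide}
Let $X$ be a Stein domain diffeomorphic to $B^{2n}$, $n\geq 3$. Then
there is a Stein domain $W$ diffeomorphic to $B^{2n}$ whose completion
has properties (a) and (b), and whose boundary has a Stein filling
containing $X$. For $n\geq 8$ one can arrange in addition that $W$
embeds symplectically into the completion of $X$.
\end{thm}

Several ideas in the proof come from earlier work. Lazarev~\cite{La}
produced contact manifolds with two fillings by performing two surgeries
in either order, and he used the second filling to detect exotic balls.
Murphy and Siegel~\cite{MS} found that attaching handles can make a
non-flexible domain flexible. The exchange of a critical handle for a
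subcritical one after stabilization occurs in~\cite{LST}, and loose top
cells are used to move Weinstein hypersurfaces in~\cite{El}.
Lemma~\ref{lem:floer} is in the spirit of Zhou's work~\cite{Zh} on
fillings of split boundaries. What lets us combine these ideas is an
explicit local construction, Lemma~\ref{lem:push}.

Our way of detecting $W$ cannot work for manifolds which embed into
$\C^n$, so it leaves the following question open.

{\em If a Stein manifold has properties (a) and (b) and embeds
symplectically into $\C^n$, is it symplectomorphic to $\C^n$?}

\section{Proof}

Let $n\geq 3$ throughout. By~\cite[Chapters 13 and 15]{CE} we may work
with Weinstein domains and Weinstein homotopies instead of Stein ones.
We write $\wh W$ for the completion of a domain $W$ and $Z$ for its
Liouville field. The {\em skeleton} is the union of the stable manifolds
of $Z$. A {\em Weinstein ball} is a contractible Weinstein domain of
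dimension at least six. Its boundary is simply connected, so it is
diffeomorphic to a ball. A {\em link} is a finite disjoint union of
parametrized Legendrian spheres, and $W\cup H_\mu$ denotes the result of
attaching handles along a link $\mu\subset\p W$. We first collect the
facts that will be used.

{\em Surgery. }Surgery on a link $\mu$ in a contact manifold $Y$ gives a
contact manifold $Y(\mu)$ containing the link $\Lambda$ of belt spheres.
The Liouville flow identifies $Y\setminus\mu$ with
$Y(\mu)\setminus\Lambda$. Conversely, every link $\Lambda$ in a contact
manifold arises in this way from a pair $(Y,\mu)$, its {\em
anti-surgery}, which is unique up to contactomorphism (see~\cite{Av}).
These operations commute when performed on disjoint links. Moreover:
\begin{itemize}
\item[(S)] A small Reeb push-off of $\Lambda$, viewed in $Y$, is
Legendrian isotopic to $\mu$.
\end{itemize}
Indeed, in the model handle $Z=-x\p_x+2y\p_y$, the flow carries the
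push-off $\{(u,\pm\eps u):|u|=1\}$ of the attaching sphere to the
push-off $\{(\sqrt\eps\,u,\pm u):|u|=1\}$ of the belt sphere. The
parametrizations agree up to $O(n)$, which does not affect surgery.

{\em Rotation classes. }Let $W$ be a Weinstein ball. A Legendrian sphere
in the boundary of a Weinstein subdomain determines, together with $Z$,
a complex trivialization of $TW$ along the sphere. Comparing it with the
global trivialization gives the rotation class in $\pi_{n-1}U(n)$. This
class is invariant under Legendrian isotopy and under the Liouville
flow, and it vanishes for the boundaries of cores and cocores. For a
sphere in $\p W$ it depends only on the contact manifold $\p W$. The
rotation classes of a link $\mu\subset\p W$ all vanish if and only if
the complex tangent bundle of $W\cup H_\mu$ is trivial.

{\em Loose Legendrians. }We fix a zigzag $\zeta(t)=(x(t),y(t),z(t))$ in
$(\R^3,dz-y\,dx)$ as follows. The function $x$ is odd and equals $t$ for
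$t\geq 1$. Its only critical point with $t\geq 0$ is a nondegenerate
minimum, with value $-c\in(-1,0)$. The function $y$ is even, has $y'<0$
on $(0,1)$, vanishes for $t\geq 1$, and satisfies $\int_0^1yx'dt=0$.
Then $z=\int_0^tyx'dt$ is odd, negative on $(0,1)$, and zero for
$t\geq 1$. Put
$$L_0=\zeta\times\{p=0\}\subset
\bigl(\R^3\times T^*\R^{n-2},\ dz-y\,dx-p\,dq\bigr).$$
Let $C\subset\R^3$ be a closed box containing $\zeta([-1,1])$ in its
interior. A {\em loose chart} for a Legendrian submanifold $L$ is a
contact embedding of $C\times\{|q|,|p|\leq R\}$ under which $L$ pulls
back to $L_0$, where $R$ exceeds a constant depending on $C$. Every
loose chart contains loose charts with $C$ and $R$ as large as we
please~\cite{Mu}. We call $L$ {\em loose} if it has disjoint loose
charts, one on each component. Murphy's h-principle (\cite{Mu}, see
also~\cite{CE,El}) states, in contact manifolds of dimension at least
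five:
\begin{itemize}
\item[(M)] A proper formal Legendrian embedding which is genuine outside
a compact set is formally isotopic, with compact support, to a loose
one. Two loose embeddings which are formally isotopic with compact
support are Legendrian isotopic with compact support.
\end{itemize}

{\em Flexibility. }A Weinstein cobordism is flexible if it is built by
successively attaching subcritical handles and handles along loose
links. In dimension $2N\geq 6$ the following statements hold. The first
three are in~\cite[Chapters 13 and 14]{CE} and the last is in~\cite{EM}.
\begin{itemize}
\item[(F1)] If smooth handles of index $\leq N$ are attached to a
Weinstein domain and the almost complex structure extends over them,
then the Weinstein structure extends so that the new cobordism is
flexible.
\item[(F2)] A flexible structure on a product cobordism is homotopic to
one without critical points.
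\item[(F3)] Two flexible structures on the same domain or manifold with
homotopic almost complex structures are Weinstein homotopic.
\item[(F4)] A flexible domain embeds exact symplectically into $\C^N$ if
it has a smooth embedding which preserves the almost complex structure
up to homotopy.
\end{itemize}

The first lemma is the key to the construction. The loose charts that it
provides are pierced by $\Lambda$.

\begin{lemma}\label{lem:push}
Let $\Lambda$ be a loose link in a contact manifold $Y^{2n-1}$ and $N$ a
neighbourhood of $\Lambda$. Then a small Reeb push-off of $\Lambda$ is
Legendrian isotopic in $Y\setminus\Lambda$ to a link $\sigma$ which is
loose in $Y$, with loose charts contained in $N$.
\end{lemma}

\begin{proof}
We treat each component in a loose chart which is large enough to
contain everything below. Choose a contact form that is standard on
these charts. There $\Lambda$ is $L_0$, and we take as its push-off the
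translate by $-\eps$ in the $z$-direction.

First we slide the zigzag of the push-off to the right. Fix
$u_0\in(1+c,2)$. The set of $t\in(0,1)$ with $0\leq x(t)\leq u_0/2$ is
compact, so for small $\eps$ we have $z(t)<-\eps/2$ on it. We claim that
\begin{equation}\label{eq:slide}
\bigl(\zeta+(u,0,-\eps)\bigr)\cap\zeta=\emptyset
\qquad\text{for }0\leq u\leq u_0.
\end{equation}
Suppose that $\zeta(t)=\zeta(t')+(u,0,-\eps)$. From $y(t)=y(t')$ and
$z(t)\neq z(t')$ we get $t'=-t$. Hence $z(t)=-\eps/2$, so that
$t\in(0,1)$, and $x(t)=u/2$. This contradicts the choice of $\eps$.

Choose a box $C$ as above which is so narrow that $C'=C+(u_0,0,-\eps)$
lies in $\{x>c\}$, and choose $R$ large enough for $C$. Let $u(q)$ be a
compactly supported function with values in $[0,u_0]$ which equals $u_0$
for $|q|\leq R+1$. For $s\in[0,1]$ consider the Legendrian embedding
$$(t,q)\mapsto
\bigl(x(t)+su(q),\ y(t),\ z(t)-\eps,\ q,\ -s\,y(t)\nabla u(q)\bigr).$$
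Its image is independent of $s$ outside a compact set, and it misses
$\Lambda$ by~\eqref{eq:slide}. For $s=0$ it is the push-off. For $s=1$
it has the loose chart $K=C'\times\{|q|,|p|\leq R\}$.

Now we shrink $K$. Over $\{x>c\}$ the curve $\zeta$ is the 1-jet of a
function $g(x)$. In the coordinates $\bar y=y-g'(x)$, $\bar z=z-g(x)$
the contact form is $d\bar z-\bar y\,dx-p\,dq$, and
$\Lambda=\{\bar y=\bar z=p=0\}$. The contact Hamiltonian $-\bar z$
generates the flow which multiplies $\bar y,\bar z,p$ by $e^{-s}$. Cut
it off outside the compact closure of the forward orbit of $K$. The
resulting Hamiltonian vanishes on $\Lambda$, so its flow preserves
$\Lambda$ and $Y\setminus\Lambda$. After a long time it has moved $K$
into $N$. Let $\sigma$ be the image of the slid push-off at that time.
\end{proof}

Let $X$ be a Weinstein ball of dimension $2n$. After a homotopy we can
write $X=U\cup H_\lambda$, where $U$ is subcritical and $\lambda$ is a
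link with $m$ components. By creating a cancelling pair if necessary, we
make $m$ even. The domain $U$ is parallelizable and homotopy equivalent
to a wedge of $m$ spheres $S^{n-1}$, and $\p U$ is simply connected. By
Smale's theory of handle decompositions, $U$ is therefore a boundary
connected sum of $m$ copies of $S^{n-1}\times B^{n+1}$.

\begin{lemma}\label{lem:constr}
There is a link $\sigma\subset\p U\setminus\lambda$ such that the
domains
$$W=U\cup H_\sigma,\qquad W^+=W\cup H_\lambda=X\cup H_\sigma$$
have the following properties.
\begin{itemize}
\item[(i)] $\sigma$ is loose in $\p X$.
\item[(ii)] $\p W$ has a Weinstein filling $W'$ containing $X$ as a
subdomain.
\item[(iii)] $W$ is a ball, and the complex tangent bundle of $W^+$ is
trivial.
\item[(iv)] For $n\geq 4$, $W^+$ is diffeomorphic to a boundary
connected sum of $m$ copies of $S^n\times B^n$.
\end{itemize}
\end{lemma}

\begin{proof}
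Let $\ell\subset\p X$ be the link of belt spheres of $H_\lambda$. We
begin by making $\ell$ loose in another contact manifold. The boundary
of $U_0=D^*S^{n-1}\times B^2$ is diffeomorphic to $S^{n-1}\times S^n$
and carries an open book with trivial monodromy. Let $\rho_0$ and
$\Lambda_0$ be the zero sections of two of its pages. Then $\Lambda_0$
is loose in $\p U_0$, the domain $U_0\cup H_{\rho_0}$ is the standard
ball, and $\Lambda_0$ is the standard unknot in the boundary of this
ball (see~\cite[Section 2]{CM}).

Let $X_1$ be the boundary connected sum of $X$ with $m$ copies of $U_0$.
Here the $i$-th sum is taken at a point of $\ell_i$ and at a point of
$\Lambda_0$ outside its loose chart. The boundary $Y_1=\p X_1$ contains
two disjoint links: the link $\rho$ made of the copies of $\rho_0$, and
the loose link $\Lambda$ with components $\Lambda_i=\ell_i\#\Lambda_0$.
Summing with the unknot in the standard sphere changes nothing, so
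$$\bigl(Y_1(\rho),\Lambda\bigr)\cong(\p X,\ell).$$
We parametrize $\Lambda$ accordingly. Let $(Y_0,\mu)$ be the
anti-surgery of $(Y_1,\Lambda)$. Then
$$Y_0(\mu)=Y_1,\qquad \bigl(Y_0(\rho),\mu\bigr)\cong(\p U,\lambda).$$
The spheres $\Lambda_i$ form a basis of $H_{n-1}(Y_1)$, so $Y_0$ is a
homotopy sphere.

Apply Lemma~\ref{lem:push} to $\Lambda\subset Y_1$ with
$N=Y_1\setminus\rho$. Perturb the resulting link $\sigma$, away from its
charts, so that it misses $\rho$. We can also prescribe the linking
numbers of the $\sigma_i$ with the $\rho_j$ in $Y_0$. To change one of
them by $\pm1$, sum $\sigma_i$ with a small standard unknot which links
$\rho_j$ once, along an isotropic arc avoiding the charts and the links.
This affects neither the charts nor the Legendrian isotopy class of
$\sigma$ in $Y_1\setminus\Lambda$. The values will be chosen below.

View $\sigma$ as a link in
$Y_0(\rho)\setminus\mu=\p U\setminus\lambda$. Its charts lie in
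$Y_1\setminus\rho\subset\p X$, which proves (i). By (S), $\sigma$ is
Legendrian isotopic to $\mu$ in $Y_0$. Hence
$Y_0(\sigma)\cong Y_1=\p X_1$, and $\p W=Y_0(\rho\cup\sigma)$ is
obtained from $\p X_1$ by surgery on a link. Attaching the corresponding
handles to $X_1$ proves (ii). In the ball $X_1\cup H_\rho$, the sphere
$\sigma_i$ has the same rotation class as $\Lambda_i$, because the two
are isotopic in $Y_1$. This is the rotation class of $\ell_i$ in $\p X$,
which is zero. So $TW^+$ is trivial.

The rest is topology. Let $T$ be the trace of the surgery on
$\mu\cup\rho\cup\sigma\subset Y_0$. The handles along $\mu_i$, $\rho_i$,
$\sigma_i$ give a basis $a_i$, $b_i$, $c_i$ of $H_n(T)$. Each of
$Y_0(\mu)$, $Y_0(\rho)$, $Y_0(\sigma)$ is a connected sum of $m$ copies
of $S^{n-1}\times S^n$. Its $(n-1)$-st homology $\Z^m$ is the cokernel
of the intersection form on the span of the $a_i$, the $b_i$ or the
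$c_i$, respectively. So this form vanishes, and the span is generated by
the spheres ${\rm pt}\times S^n$. In particular, all $a_i,b_i,c_i$ are
represented by embedded spheres with trivial normal bundle.

Since $\rho_i$ and $\sigma_i$ are homologous to $\Lambda_i$ in $Y_1$,
suitable orientations give $a_i\cdot b_j=a_i\cdot c_j=\delta_{ij}$. The
numbers $k_{ij}=c_i\cdot b_j$ are, up to sign, the linking numbers at
our disposal. We choose $(k_{ij})$ block diagonal with blocks
$$\begin{pmatrix}0&1\\(-1)^{n+1}&0\end{pmatrix}.$$
Then the form on the span of all $b_i$ and $c_i$ is unimodular, so
$\p W$ is a homology sphere. It follows that $H_{n-1}(W)=0$. As $W$ is
obtained from a wedge of $m$ spheres $S^{n-1}$ by attaching $m$ cells of
dimension $n$, it is contractible. This completes (iii).

Finally, $H_n(W^+)$ is the orthogonal complement of the $a_i$ and $b_i$
in $H_n(T)$. It has the basis $e_i=c_i-b_i-\sum_jk_{ij}a_j$, and
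$$e_i\cdot e_j=e_i\cdot c_j=-(-1)^nk_{ji}-k_{ij}=0.$$
For $n\geq4$ the normal bundle of an embedded $n$-sphere in $T$ depends
only on its homology class, and it is additive on orthogonal
classes~\cite{Wa}. Each $e_i$ is a sum of three mutually orthogonal
classes with trivial normal bundle, so its normal bundle is trivial. By
Wall's classification~\cite{Wa}, a $2n$-ball with $n$-handles is
determined by its intersection form and these normal bundles. This
proves (iv).
\end{proof}

From now on $\sigma$, $W$ and $W^+$ are as in Lemma~\ref{lem:constr}.
The link $\sigma$ is loose once the handles $H_\lambda$ are present. The
point of the next three lemmas is that these handles cost nothing as
soon as there is an extra dimension.

\begin{lemma}\label{lem:chart}
Let $L$ be a loose link in a closed contact manifold $(Y,\alpha)$. Let
$(B,d\beta)$ be an exact symplectic manifold and $D\subset B$ a
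connected Lagrangian submanifold with $\beta|_D=0$. Then $L\times D$ is
loose in $(Y\times B,\eps\alpha+\beta)$ for all small $\eps>0$.
\end{lemma}

\begin{proof}
Choose Darboux coordinates $|q|,|p|\leq\delta$ in $B$ with $D=\{p=0\}$.
Then $\beta=df-p\,dq$ for a function $f$ vanishing on $D$. Let $\Phi_t$
be the Reeb flow of $\alpha$. The map
$$(y,q,p)\mapsto
\bigl(\Phi_{f(q,p)/\eps}(y),\ q/\sqrt\eps,\ p/\sqrt\eps\bigr)$$
is a contactomorphism onto
$\bigl(Y\times\{|q|,|p|\leq\delta/\sqrt\eps\},\alpha-p\,dq\bigr)$ which
takes $L\times D$ to $L\times\{p=0\}$. On a large loose chart of $L$,
the form $\alpha$ is the standard form times a positive function. After
dividing $p$ by this function we find, for small $\eps$, a loose chart
of $L\times\{p=0\}$ over the given chart.
\end{proof}

\begin{lemma}\label{lem:prod}
For every Weinstein domain $V$ of dimension $2k>0$, the product
$\wh W\times\wh V$ is deformation equivalent to $\C^n\times\wh V$.
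\end{lemma}

\begin{proof}
By (F3) it suffices to deform the product to a flexible structure. We
may assume that $V$ is connected, that its Liouville field is
Morse--Smale, and that its Morse function $\psi$ has a unique minimum
$v_0$. Arrange $\psi(v_0)=0$, that the other critical points of index
$<k$ have values close to $2$, and that those of index $k$ have value
$3$. On $\wh W^+$ choose a Morse function $\phi$ whose critical values
are close to $0$ on $U$, equal to $1$ on $H_\sigma$, and equal to $3$ on
$H_\lambda$. In $\wh W^+\times\wh V$ consider
$$Q=\{\phi+\psi\leq 9/2\},\qquad\Sigma=\{\phi+\psi=7/2\}.$$

We claim that $Q$ is flexible. All critical points below $\Sigma$ are
subcritical. Those of $Q$ above $\Sigma$ are the points $(s,v)$ on level
$4$, where $s$ is a critical point in $H_\sigma$ and $v$ has index $k$.
We must show that their attaching link in $\Sigma$ is loose.

By the Morse--Smale condition, the stable manifold of each such $v$
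meets the unstable manifold of $v_0$, and hence the level $\{\psi=1\}$.
Choose a small ball $B_v$ around a point of this intersection which
meets the skeleton of $V$ only in a disc $D_v$ of that stable manifold.
We can assume that no trajectory meets two of these balls. Let
$\p X_\eps\subset\wh W^+$ be the image of $\p X$ under the Liouville
flow for time $\log\eps$. The hypersurface $\p X_\eps\times B_v$ is
transverse to the Liouville field of the product, and each trajectory
meets it at most once. A trajectory through it comes from a critical
point in $X\times\{v_0\}$, of value at most $3$. It either tends to some
$(s,v)$ or escapes to infinity. So it crosses $\Sigma$ exactly once. We
obtain disjoint contact embeddings
$$(\p X\times B_v,\ \eps\alpha+\theta_V)\hookrightarrow\Sigma,$$
where $\alpha$ is the contact form of $\p X$ and $\theta_V$ the
Liouville form of $V$. The attaching link pulls back to
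$\sigma\times D_v$. The claim now follows from
Lemma~\ref{lem:constr}(i) and Lemma~\ref{lem:chart}.

Next raise the critical value of $\phi$ on $H_\lambda$ from $3$ to
$17/4$. The level $9/2$ of $\phi+\psi$ stays regular. This exhibits $Q$
as a domain $A$ with completion $\wh W\times\wh V$, together with $m$
subcritical handles of index $n$ which come from
$H_\lambda\times\{v_0\}$. Since $W$ is contractible, the cores of these
handles close up to $n$-spheres in $W^+\times\{v_0\}$. The complex
bundle $TQ$ is trivial on these spheres by Lemma~\ref{lem:constr}(iii).

By general position the spheres are homotopic to disjoint embedded
spheres in $\p Q$. Their normal bundles have rank $n+2k-1>n$, so they
have framings compatible with complex trivializations of $TQ$. Hence we
can attach handles of index $n+1\leq n+k$ along them, extending the
almost complex structure. By (F1) we get a Weinstein domain
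$Q'\supset Q$ with $Q'\setminus Q$ flexible. Then both $Q'$ and the
cobordism $Q'\setminus A$ are flexible. This cobordism has handles of
index $n$ and $n+1$ only, and their incidence matrix over $\Z[\pi_1V]$
is the identity. It is therefore a product by the s-cobordism theorem.
By (F2), $A$ is deformation equivalent to the flexible domain $Q'$.
\end{proof}

\begin{lemma}\label{lem:cont}
$\wh W\times\R$ is contactomorphic to the standard $\R^{2n+1}$.
\end{lemma}

\begin{proof}
We regard the skeleton of a Weinstein domain as a subset of the level
$z=0$ in its contactization. The backward flow of the contact vector
field $Z+z\p_z$ preserves the skeleton and pushes every compact set into
any given neighbourhood of it. The skeleton of $W$ is
$\Delta=\Delta_U\cup D$, where $\Delta_U$ is the skeleton of $U$ and $D$
consists of the stable discs of $H_\sigma$. Thus $D$ is a properly
embedded Legendrian in $(\wh W\times\R)\setminus\Delta_U$.

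Let $\kappa\subset\p U$ be a link whose rotation classes in $W$ vanish.
The backward trajectories of $Z$ through $\kappa$ form Legendrian
cylinders in $\wh W\times\R$. By Gromov's h-principle for Legendrian
immersions (see~\cite[Chapter 7]{CE}), they can be capped off by
immersed Legendrian discs. Generically the capped cylinders are
embedded, disjoint from each other and disjoint from $\Delta_U$. If
$\kappa$ misses $\sigma$, they are also disjoint from $D$. By the
Legendrian neighbourhood theorem, the identity near $\Delta_U$ extends
to a contact embedding
$$\Psi_\kappa:O_\kappa\to\wh W\times\R,$$
where $O_\kappa$ is a neighbourhood of the skeleton in the
contactization of $U\cup H_\kappa$. We use this twice.

First take $\kappa=\lambda$, which is allowed because $TW^+$ is trivial.
Outside any neighbourhood of $\Delta_U$, the capped cylinders stay at
positive distance from $D$. So after shrinking $O_\lambda$, the preimage
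of $D$ is just the part in $O_\lambda$ of the Liouville cylinder over
$\sigma$ in $\wh X\times\{0\}$. For some $\delta>0$ and all small
$\eps$, the set $O_\lambda$ contains a region
$$\p X\times\{1<r<2,\ |z|<\delta\}$$
with contact form $\eps r\alpha+dz$, in which $D$ is
$\sigma\times\{z=0\}$. Lemma~\ref{lem:chart}, with $\beta=dz/r$, shows
that $D$ is loose in the complement of $\Delta_U$.

Second, let $\kappa$ be a loose link in $\p U$ which is formally
isotopic to $\sigma$. Then $U\cup H_\kappa$ is the standard ball by
(F3), so its contactization is standard. Contracting a large Darboux
ball, we find a closed Darboux ball in $O_\kappa$ with the skeleton in
its interior. Its image under $\Psi_\kappa$ is a Darboux ball
$B\subset\wh W\times\R$ with $\Delta_U\subset{\rm int}\,B$.

Since $\wh W\times\R$ is diffeomorphic to $\R^{2n+1}$, there is a
compactly supported smooth isotopy, fixed near $\Delta_U$, which moves
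$\Delta$ into ${\rm int}\,B$. It turns $D$ into a formal Legendrian in
${\rm int}\,B\setminus\Delta_U$ which is genuine outside a compact set.
By the first part of (M) we can replace this by a loose Legendrian
$D'\subset{\rm int}\,B\setminus\Delta_U$. By the second part, a
compactly supported contact isotopy of the complement of $\Delta_U$
takes $D$ to $D'$. So $\Delta$ lies in the interior of a Darboux ball.
Using the flow of $Z+z\p_z$ we see that every compact set does.

Hence $\wh W\times\R$ is exhausted by closed Darboux balls
$B_j\subset{\rm int}\,B_{j+1}$. Parametrize them by standard balls
exhausting $\R^{2n+1}$. By the contact disc
theorem~\cite[Section 2.6]{Ge}, applied in ${\rm int}\,B_{j+1}$, we can
inductively modify the parametrization of $B_{j+1}$ so that it extends
that of $B_j$. The union of these maps is the desired contactomorphism.
\end{proof}

\begin{lemma}\label{lem:emb}
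For $n\geq 8$ the domain $W^+$, and hence $W$, embeds symplectically
into $\wh X$.
\end{lemma}

\begin{proof}
The link $\sigma$ is loose in the sphere $\p X$. By (M) it is isotopic
to a link which lies in a Darboux ball and is loose there. So $W^+$ is
deformation equivalent to the boundary connected sum of $X$ and a
flexible domain $F$. By Lemma~\ref{lem:constr}, $TF$ has a complex
trivialization and $F$ is a boundary connected sum of copies of
$S^n\times B^n$.

Embed $F$ smoothly into $\C^n$, preserving orientations. On each summand
the induced trivialization of $TF$ differs from the complex one by an
element of $\pi_nSO(2n)$. The map $\pi_nSO(n)\to\pi_nSO(2n)$ is onto for
$n\neq1,3,7$, so we can remove this difference by twisting the factor
$B^n$. By (F4), $F$ embeds exact symplectically into $\C^n$. After
rescaling, it embeds into a Darboux ball in $\wh X\setminus X$. Choose a
primitive of the symplectic form which extends the Liouville forms of
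$X$ and $F$, and join the two domains by an arc on which this primitive
has integral zero. Adding a thin Weinstein 1-handle along the arc embeds
the boundary connected sum. The Liouville flow of $\wh X$ adjusts the
scale.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hide}]
Combine Lemmas~\ref{lem:constr}, \ref{lem:prod}, \ref{lem:cont}
and~\ref{lem:emb}.
\end{proof}

The last lemma is needed only to distinguish infinitely many examples.
We write $SH$ for symplectic cohomology.

\begin{lemma}\label{lem:floer}
Let $P$ and $M$ be connected Liouville domains, with $M$ contractible
and of positive dimension. Let $\K$ be a field with $SH(P;\K)=0$. Let
$E$ be a connected exact symplectic manifold obtained from
$\wh P\times\wh M$ by replacing a compact subset by another one. Then
$SH(X;\K)=0$ for every Liouville domain $X$ with an exact embedding of
codimension zero into $E$.
\end{lemma}

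\begin{proof}
Enlarge $P$ and $M$ so that the modified region, which we take to
contain $X$, lies inside $P\times M$. Choose a nondegenerate Hamiltonian
$h$ on $\wh P$ of the usual convex shape: a very $C^2$-small Morse
function on $P$, and linear at infinity. Take its slope so large that
$1\in H^*(P)$ maps to zero in $HF^*(h)$. Let $a$ be larger than all
differences of actions of its orbits.

The Liouville flow provides a standard symplectic ball
$B\subset\wh M\setminus M$ of radius $\sqrt a$. Denote its centre by
$m_0$ and its coordinate by $w$. Let $g$ be a Morse function on $\wh M$,
linear with positive slope at infinity, which equals $|w|^2/2$ on $B$.
For small $\eps>0$, let $H$ be equal to $h+\eps g$ outside the modified
region and a $C^2$-small Morse function on it. Outside that region we
use a product almost complex structure, standard on $B$ and of contact
type on the ends of both factors. Generic choices on the factors and in
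the modified region give transversality. The maximum principle in each
factor gives compactness.

The constant orbits span a subcomplex of $CF^*(H)$ which computes
$H^*(E)$. The quotient $CF^*_+(H)$ is generated by the pairs
$(\gamma,m)$, where $\gamma$ is a nonconstant orbit of $h$ and $m$ is a
critical point of $g$. In our convention, solutions of Floer's equation
that do not depend on $t\in\R/\Z$ are negative gradient lines, and the
output of the differential is at $s=-\infty$. For small $\eps$ all Floer
cylinders have energy less than $a$.

We claim that a Floer cylinder with output in $\wh P\times\{m_0\}$ is
contained in this fibre. Wherever the cylinder lies in $\wh P\times B$,
its second component $v$ solves
$$\p_sv+i\p_tv+\eps v=0.$$
Hence $e^{\eps s}v$ is holomorphic, $\log|v|$ is subharmonic, and
$\Delta|v|^2=4|\p_sv|^2$. Suppose that $v$ does not vanish identically
near $s=-\infty$. Then $\log|v|$ has asymptotic slope at least
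$2\pi-\eps$ there. Let $\tau$ be a regular value of $|v|$ slightly
smaller than $\sqrt a$, and let $\Omega$ be the component of
$\{|v|<\tau\}$ containing the negative end. Its boundary is compact. If
$\Omega$ also contains the positive end, then $v\to0$ there and the
asymptotic slope of $\log|v|$ is negative. In either case the outward
flux of $\log|v|$ through $\p\Omega$ is at least $2\pi-\eps$. So
$$\int_\Omega|\p_sv|^2=\frac14\int_{\p\Omega}\p_\nu|v|^2
\geq\frac{\tau^2}{2}(2\pi-\eps)>a,$$
which is impossible. Thus $v$ vanishes near $s=-\infty$, and the claim
follows by unique continuation.

The cylinders in the fibre are those of $h$, and their normal operator
$\p_s+i\p_t+\eps$ is invertible. So we obtain a chain map
$\pi:CF^*(H)\to CF^*(h)$ by sending $(\gamma,m_0)$ to $\gamma$, for
every orbit $\gamma$ of $h$, and all other generators to zero.

The induced map $CF^*_+(H)\to CF^*_+(h)$ is a quasi-isomorphism. To see
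this, filter both sides by the action of $\gamma$. A cylinder which
preserves this action has energy $O(\eps)$. It therefore stays near some
$\gamma\times\wh M$, where all data are products. So the associated
graded complex of $CF^*_+(H)$ has one copy of the Morse complex of $g$
for each $\gamma$. On this copy $\pi$ induces the restriction
$H^*(M)\to H^*(\{m_0\})$, which is an isomorphism.

By the choice of $h$, the class $1$ lies in the image of the connecting
map $HF^{*-1}_+(h)\to H^*(P)$. By naturality, the image of
$HF^{*-1}_+(H)\to H^*(E)$ contains a class $e$ whose component of degree
zero is $1$. So $e$ is invertible and maps to zero in $HF^*(H)$.
Viterbo's construction of the transfer map~\cite{Vi} changes the
Hamiltonian near $X$ and adds a constant elsewhere, so it applies to
$H$. It shows that the unital ring homomorphism
$H^*(E)\to H^*(X)\to SH(X;\K)$ factors through $HF^*(H)$. Hence an
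invertible element of $SH(X;\K)$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M$ be a Weinstein domain for Ramanujam's contractible affine
surface. It has $SH(M;\K)\neq0$ for every field $\K$ (\cite{SS},
\cite[Section 5]{Se}). The product $D^*T^{n-2}\times M$ has trivial
tangent bundle and the homotopy type of $T^{n-2}$. So it can be made
contractible by attaching Weinstein handles of index at most $n-1$. Call
the resulting ball $X_n$. By the K\"unneth formula~\cite{Oa} and the
invariance of $SH$ under subcritical handles~\cite{Ci2}, we have
$SH(X_n;\K)\neq0$ for every field $\K$.

Apply Theorem~\ref{thm:hide} to $X_n$. We get a ball $W$ whose
completion satisfies (a) and (b), and a filling $W'\supset X_n$ of
$\p W$. Suppose that (c) fails. Then $W$ embeds into a subcritical
domain, and by~\cite{Ci1} into a split domain $V\times B^2$. The
embedding is exact because $W$ is a ball. So we can remove $W$ and glue
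in a rescaled copy of $W'$ with a collar. The result is an exact filling
of $\p(V\times B^2)$ which contains $X_n$. By Zhou's theorem~\cite{Zh},
every exact filling of such a boundary has vanishing symplectic
cohomology. Viterbo's transfer map now gives $SH(X_n)=0$, a
contradiction.

Finally, let $n\geq8$ and let $p$ be a prime. Lazarev and
Sylvan~\cite{LS}, building on~\cite{AS}, show that a Weinstein domain of
dimension at least ten has a diffeomorphic Weinstein subdomain whose
wrapped Fukaya category is zero over $\F_p$ and unchanged over $\F_q$
for all primes $q\neq p$. For a Weinstein domain this category vanishes
exactly when $SH$ does (see~\cite{CDGG}). Starting from $X_{n-2}$, we
thus get balls $P_p$ such that $SH(P_p;\F_q)=0$ if and only if $q=p$.

Apply Theorem~\ref{thm:hide} to the ball $P_p\times M$, and call the
result $W_p$. Its completion satisfies (a) and (b), and it satisfies (c)
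by the argument just given. Suppose that $\wh W_q$ embeds symplectically
into $\wh W_p$ for some $q\neq p$. Every compact subset of $\wh W_p$
embeds into $\wh P_p\times\wh M$, and hence so does $W_q$. Replacing
$W_q$ by the other filling of its boundary gives a manifold $E$ as in
Lemma~\ref{lem:floer} which contains $P_q\times M$. That lemma yields
$SH(P_q\times M;\F_p)=0$, contradicting the K\"unneth formula. So none
of the manifolds $\wh W_p$ embeds into another.
\end{proof}

\end{document}
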